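\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

\begin{document}
\title[K\"ahler structures on negatively curved homotopy types]{Boundedness of K\"ahler structures on negatively curved homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold homotopy equivalent to a closed Riemannian manifold $Y$ of negative sectional curvature. We prove that the K\"ahler--Einstein volume of $X$, its signed Euler characteristic and the volume of $Y$ agree up to factors that depend only on the dimension and the pinching of $Y$. Consequently, in every dimension, the compact K\"ahler manifolds homotopy equivalent to $Y$ form finitely many deformation families.
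\end{abstract}

\maketitle

\section{Introduction}

The following prediction of S.-T. Yau dates from the 1970s.

\medskip
\noindent\textbf{Conjecture.} A compact K\"ahler manifold of complex dimension at least two with negative sectional curvature has a unique complex structure, up to conjugation.
\medskip

\noindent Among K\"ahler structures, uniqueness is known for quotients of the $2$-ball (Yau \cite{Yau77}), under strongly negative curvature (Siu \cite{Siu80}), and for surfaces (Zheng \cite{Zhe95}). Chen and Yang \cite{CY18} widened the problem to all compact K\"ahler manifolds $X$ with the homotopy type of a negatively curved Riemannian manifold $Y$. Building on Gromov's theorem that $(-1)^n\chi(X)>0$, where $n=\dim X$ \cite{Gro91}, they proved that $K_X$ is ample.

Thus each such $X$ belongs to a moduli space of canonically polarized manifolds. There are infinitely many of these spaces, however, and it was not known that $Y$ confines $X$ to finitely many of them. This requires an upper bound for the canonical volume $K_X^n$. Our first result gives such a bound, of the correct order.

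\begin{theorem}\label{main}
For every $n\geq1$ and $a\geq 1$ there is a constant $C=C(n,a)$ with the following property. Let $X$ be a compact K\"ahler manifold of dimension $n$ which is homotopy equivalent to a closed Riemannian manifold $Y$ with $-a^2\leq\sec\leq-1$. Then
$$K_X^n\leq C\,\chi(X,K_X).$$
Moreover, the ratio of any two of the positive numbers
$$\Vol(Y),\qquad K_X^n,\qquad \chi(X,K_X),\qquad (-1)^n\chi(X)$$
is at most $C$.
\end{theorem}

\noindent For ball quotients these four numbers are proportional, by Hirzebruch's principle. In Theorem \ref{main}, no relation is assumed between the metric of $Y$ and the complex structure of $X$. Our second result is the resulting finiteness theorem.

\begin{theorem}\label{finite}
The compact K\"ahler manifolds homotopy equivalent to a given closed manifold of negative sectional curvature form finitely many deformation families. More generally, for given $n$, $a$ and $e$, the manifolds $X$ of Theorem \ref{main} with $|\chi(X)|\leq e$ form finitely many deformation families, even when $Y$ is allowed to vary.
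\end{theorem}

This falls short of the uniqueness that Yau predicted, which we do not prove. For fixed $Y$, the finiteness can be deduced from earlier results in two cases: when $b_2=1$, by an argument of Koll\'ar \cite{Kol91}, and when $n\leq4$, from Riemann--Roch and the Miyaoka--Yau inequality (cf.\ \cite{Kot08,ST16}). For general projective manifolds it is false: Schreieder and Tasin \cite{ST16} showed that for $n\geq4$ the number $c_1^n$ can be unbounded on a fixed smooth manifold. Li \cite{Li19} refined Gromov's theorem to a family of sharp Chern number inequalities, which involve only the $\chi_y$-genus. The ampleness theorem of \cite{CY18} has recently been extended to all compact manifolds without entire curves, in \cite{OAI26} in the K\"ahler case and in \cite{LSWZ26,QT26} in general. Hence ``K\"ahler'' may be replaced by ``complex, without entire curves'' in both theorems.

\medskip
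Here is the idea of the proof. Following Gromov, we twist the canonical bundle of the universal cover by a small power $K^\eps$. The $L^2$ holomorphic sections then have von Neumann dimension $p(\eps)$, which is at least a constant times $\eps^nK_X^n$ for suitable $\eps$. A rescaling of the Riemann--Roch formula shows that $(1+2\eps)^n\chi(X,K_X)-p(\eps)$ is a combination, with coefficients $O(\eps)$, of higher indices attached to the Pontryagin classes of $Y$. The main estimate, Theorem \ref{general}, bounds each higher index by $\eps^{-1/2}p(\eps)$ times a logarithm. K\"ahler geometry gives a bound of order $\eps^{-1/2}$ for the entropy of the Bergman kernel. Negative curvature makes a higher index at most \emph{linear} in this entropy, whatever its degree. As $\eps\cdot\eps^{-1/2}\to0$, the correction is smaller than the main term.

The higher index theorem is due to Connes and Moscovici \cite{CM90}, and the use of probability measures to smooth bounded cocycles comes from Gromov \cite{Gro82}. Section \ref{cocycles} uses Mineyev's averaging along geodesics \cite{Min01} and Cannon's cone types \cite{Can84}. It also uses heavy paths in trees \cite{ST83} and the dyadic treatment of triangular truncation \cite{KP70}.

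\section{Background materials}

From now on $X$ and $Y$ are as in Theorem \ref{main}. We identify their cohomology rings and their fundamental group $\Gamma$ through a homotopy equivalence, and write $\tilde X,\tilde Y$ for the universal covers. The notation $A\lesssim B$ means that $A\leq CB$ with $C$ depending only on $n$ and $a$. The same convention applies to $O(1)$, and $O_R(1)$ may also depend on $R$.

\subsection{The Hilbert polynomial}
By \cite[Theorem 1.1]{CY18}, $K_X$ is ample and $X$ has a K\"ahler metric $\omega$ with $\mathrm{Ric}(\omega)=-\omega$. All distances and integrals on $X$ and $\tilde X$ refer to this metric. Put $K=c_1(K_X)$, $V=K^n$ and
$$p(t)=\int_X e^{(\frac12+t)K}\hat A(X).$$
This polynomial has leading term $Vt^n/n!$, and $p(m)=\chi(X,K_X^{m+1})$ for integers $m$.

The higher signatures for $\Gamma$ are homotopy invariant \cite{Mis74,CM90}. Since $Y$ is aspherical, Poincar\'e duality then shows that
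\begin{equation}\label{pont}
\text{$X$ and $Y$ have the same rational Pontryagin classes.}
\end{equation}

\begin{lemma}\label{poly}
We have $|p(t)|\lesssim V$ for $0\leq t\leq 3$. For each integer $q\geq1$ there is $\eps\in\{\frac1q,\frac1{2q},\dots,\frac1{(n+1)q}\}$ with $|p(\eps)|\gtrsim q^{-n}V$.
\end{lemma}

\begin{proof}
An ample line bundle $L$ satisfies $h^0(L)\leq L^n+n$ \cite{Fuj75}. With Kodaira vanishing this gives
\begin{equation}\label{values}
0\leq p(m)\leq (m+1)^nV+n\qquad(m=1,\dots,n+1).
\end{equation}
The first claim follows by interpolation. For the second, express the leading coefficient of $p$ as its divided difference at the $n+1$ listed points.
\end{proof}

\subsection{Bergman projections}
Let $\eps$ be the reciprocal of a positive integer, with $p(\eps)\neq0$. As $\tilde X$ is contractible, $K_{\tilde X}$ has a root $K^\eps$, unique up to isomorphism. A finite central extension $\hat\Gamma$ of $\Gamma$ acts on it and preserves its metric, whose curvature is $\eps\omega$. Put $E=K_{\tilde X}\otimes K^\eps$.

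Let $P$ be the orthogonal projection onto the $L^2$ holomorphic sections of $E$, let $P(x,y)$ be its kernel, and set
$$b(x)=P(x,x)=\int_{\tilde X}|P(x,y)|^2dy.$$
Let $D=\bar\partial+\bar\partial^*$ act on $E$-valued $(0,*)$-forms. The Bochner--Kodaira formula gives $D^2\geq\eps$ in positive degrees. Hence $P$ is the projection onto $\ker D$, and the rest of the spectrum of $D$ avoids $(-\sqrt\eps,\sqrt\eps)$. By the $L^2$-index theorem \cite{Ati76}, \cite[\S2.3]{Gro91},
$$\int_Xb=p(\eps).$$
In particular $p(\eps)>0$, and $b>0$ outside a proper analytic subset. In the same way, the Bergman density of $E^2$ has integral $p(1+2\eps)\lesssim V$.

\begin{lemma}\label{dimension}
Let $\beta\geq0$ be a continuous $\Gamma$-invariant function which is positive almost everywhere. There is an invariant function $B_\beta\geq0$ with $\int_XB_\beta\lesssim V$ such that, wherever $\beta(x)>0$,
$$\frac{|s(x)|^2}{\beta(x)}\leq B_\beta(x)\int_{\tilde X}\frac{|s|^2}{\beta}\qquad\text{for all holomorphic sections $s$ of $E^2$.}$$
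\end{lemma}

\begin{proof}
Take for $B_\beta$ the Bergman density for the weight $1/\beta$. Its integral is the von Neumann dimension of the weighted space, normalized as above. Since $\beta$ is bounded, this space injects continuously and equivariantly into the unweighted one, so its dimension is at most $p(1+2\eps)$.
\end{proof}

The next lemma is the usual Combes--Thomas estimate.

\begin{lemma}\label{agmon}
There is $c_n>0$ such that $\|e^\phi Pg\|\leq2\|e^\phi g\|$ for every compactly supported $L^2$ section $g$ and every real Lipschitz function $\phi$ with $|d\phi|\leq c_n\sqrt\eps$.
\end{lemma}

\begin{proof}
By truncation and Fatou's lemma we may assume that $\phi$ is bounded. For small $c_n$, the operator $e^\phi De^{-\phi}-D$ has norm at most $\sqrt\eps/4$. So the resolvent of $e^\phi De^{-\phi}$ has norm at most $4/\sqrt\eps$ on the circle $|z|=\sqrt\eps/2$. Integrating over this circle gives $\|e^\phi Pe^{-\phi}\|\leq2$.
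\end{proof}

\subsection{Higher indices}
Fix a relatively compact Borel fundamental domain $F\subset\tilde X$. By Lemma \ref{agmon} and the mean value inequality, the function $\gamma\mapsto\sup_{F\times\gamma F}|P|$ is square summable on $\Gamma$ against some exponential weight. The hyperbolic group $\Gamma$ has the rapid decay property \cite{Har88,Jol90}: the norm on $\ell^2(\Gamma)$ of convolution by a function is controlled by a polynomially weighted $\ell^2$-norm of that function. Therefore
\begin{equation}\label{absolute}
\sup_{x_0}\int_{\tilde X^k}|P(x_0,x_1)P(x_1,x_2)\cdots P(x_k,x_0)|\,dx_1\cdots dx_k<\infty .
\end{equation}
We use \eqref{absolute} only for convergence, so its dependence on $X$ does not matter. For a bounded invariant Borel function $\phi$ on $\tilde X^{k+1}$, put
$$\tau(\phi)=\int_{F\times\tilde X^k}\phi(x_0,\dots,x_k)\,P(x_0,x_1)\cdots P(x_k,x_0).$$

A \emph{bounded cocycle} will be a bounded, alternating, $\Gamma$-invariant Borel function $c:\tilde Y^{k+1}\to\R$ with zero coboundary. Its restriction to an orbit defines a class $[c]\in H^k(\Gamma,\R)=H^k(Y,\R)$. For an equivariant Borel family $(\mu_x)_{x\in\tilde X}$ of probability measures on $\tilde Y$, put
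$$c_\mu(x_0,\dots,x_k)=\int c\;d\mu_{x_0}\cdots d\mu_{x_k}.$$

\begin{proposition}\label{index}
For even $k>0$ there is a constant $\kappa\neq0$, depending only on $k$ and $n$, such that
$$\tau(c_\mu)=\kappa\int_X[c]\,e^{(\frac12+\eps)K}\hat A(X).$$
\end{proposition}

\begin{proof}
For two families $\mu,\mu'$, the antisymmetrized prism operator writes $c_\mu-c_{\mu'}$ as the coboundary of a bounded invariant alternating function $\psi$ of $k$ variables. By invariance and $P^2=P$, each term of this coboundary contributes $\pm\tau(\psi)$. Now $\tau(\psi)=0$, because a cyclic permutation of $k$ variables is odd. So we may assume that $\mu$ is carried by one orbit and is given by the translates of a smooth compactly supported function.

Choose an odd smooth function $f$ with $f(\pm\infty)=\pm1$ whose derivative has a smooth, compactly supported Fourier transform. For $t>0$, let $e_t$ be the usual index idempotent built from $f(tD)$. Then $R_t=e_t-\mathrm{diag}(0,1)$ is an invariant smoothing operator whose propagation is at most a constant times $t$. The higher index theorem states that
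$$\int_{F\times\tilde X^k}c_\mu\cdot\operatorname{tr}\bigl(R_t(x_0,x_1)\cdots R_t(x_k,x_0)\bigr)=\kappa\int_X[c]\operatorname{ch}(E)\operatorname{Td}(X).$$
This is \cite[\S5]{CM90} for free actions. It holds for proper cocompact actions, such as that of $\hat\Gamma$, by \cite{PPT15}; see also \cite{MM01}.

Let $t\to\infty$. By the spectral gap, the kernel of $R_t-\mathrm{diag}(P,0)$ and its derivatives tend to zero in $L^2(F\times\tilde X)$ faster than any power of $t$. Beyond the propagation of $R_t$ this kernel is that of $-P$, which decays exponentially in $L^2$. So the convergence holds with every polynomial weight, and rapid decay allows us to pass to the limit.
\end{proof}

\section{The proof of Theorem \ref{main}}

We shall deduce Theorem \ref{main} from the following estimate.

\begin{theorem}\label{general}
Let $\eta$ be a closed form on $Y$ of even degree $k\geq4$, with $|\eta|\leq1$. If $1/\eps$ is a positive integer and $p(\eps)\neq0$, then
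$$\left|\int_X[\eta]\,e^{(\frac12+\eps)K}\hat A(X)\right|\lesssim\eps^{-1/2}\Bigl(1+\log^+\frac V{p(\eps)}\Bigr)p(\eps).$$
\end{theorem}

Write $H(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ for the relative entropy of two probability measures. It does not increase when both measures are pushed forward by a map. Theorem \ref{general} splits into two statements about relative entropy. The first uses the curvature of $Y$ and is proved in Section \ref{cocycles}.

\begin{proposition}\label{linear}
The class of $\eta$ is represented by a bounded cocycle $c$ such that, for every family $\mu$, every $x\in\tilde X$ and every probability measure $\nu$ on $\tilde Y$,
$$\left|\int_{\tilde X^k}c_\mu(x,x_1,\dots,x_k)P(x,x_1)\cdots P(x_k,x)\right|\lesssim\int_{\tilde X}|P(x,y)|^2\bigl(1+H(\mu_y|\nu)\bigr)dy.$$
\end{proposition}

The second uses the complex geometry of $X$. Its constant does not involve the injectivity radius or the diameter of $X$, on which we have no control.

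\begin{proposition}\label{entropy}
There are equivariant Borel families $\mu,\nu$ of probability measures on $\tilde Y$ such that
$$\int_{F\times\tilde X}|P(x,y)|^2H(\mu_y|\nu_x)\lesssim\eps^{-1/2}\Bigl(1+\log^+\frac V{p(\eps)}\Bigr)p(\eps).$$
\end{proposition}

\begin{proof}
We ignore the null set where $b=0$. Choose a unit vector in $E_x$ and regard $f_x=P(\cdot,x)/\sqrt{b(x)}$ as a holomorphic section of $E$ of norm one. Define Markov kernels
$$M(x,y)=|f_x(y)|^2,\qquad M_2(x,z)=\int M(x,y)M(y,z)\,dy.$$
They satisfy $M(x,y)\leq b(y)$, $M(x,x)=b(x)$ and $b(x)M(x,y)=b(y)M(y,x)$.

Let $\mu_x$ and $\nu_x$ be the images of $M(x,\cdot)$ and $M_2(x,\cdot)$ under an equivariant Borel map $\tilde X\to\tilde Y$. Pick $x\in F$ with density $b/p(\eps)$, then $y$ with density $M(x,\cdot)$, then $z$ with density $M(y,\cdot)$. Modulo $\Gamma$, the point $y$ has the same law as $x$. It suffices to prove that
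\begin{equation}\label{goal}
\E\log^+\frac{M(y,z)}{M_2(x,z)}\lesssim\eps^{-1/2}\Bigl(1+\log^+\frac V{p(\eps)}\Bigr).
\end{equation}
Since $M(x,y)M(y,z)=b(z)|f_x(y)f_z(y)|^2/b(y)$, Lemma \ref{dimension} for the section $f_xf_z$ gives
\begin{equation}\label{twostep}
M(x,y)M(y,z)\leq B_b(y)M_2(x,z).
\end{equation}

Next we construct a weight. Let $v(y)$ be the volume of the unit ball at $y\in\tilde X$. For $g\geq0$ put
$$\hat g(y)=\frac1{v(y)}\int_{\tilde X}e^{-Ad(y,y')}g(y')\,dy'.$$
By the Bishop--Gromov inequality we can fix $A=A(n)$ so that $\int v(y)^{-1}e^{-Ad(y,y')}dy\lesssim1$. Thus $\int_{\tilde X}\hat g\lesssim\int_{\tilde X}g$, and likewise $\int_X\hat b\lesssim p(\eps)$.

If $s$ is a holomorphic section of $E$, then $g=|s|^2$ satisfies $\Delta g\geq-C_ng$. The mean value inequality of Li and Schoen \cite{LS84}, applied to $e^{\sqrt{C_n}\,t}g$ on $\tilde X\times\R$, gives $g\lesssim\hat g$. Summing over an orthonormal basis gives $b\lesssim\hat b$. Put
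$$w_x=\hat{|f_x|^2}\big/\,\hat b.$$
Then $0<w_x\leq1$, the function $\log w_x$ is $2A$-Lipschitz, and
\begin{equation}\label{weight}
|f_x|^2\lesssim w_x\hat b,\qquad\int_{\tilde X}w_x\hat b\lesssim1.
\end{equation}

Let $t=\min\{\frac12,\frac{c_n}{2A}\}\sqrt\eps$, and let $g$ be a compactly supported section with $\|w_x^tg\|\leq1$. By \eqref{weight} and Lemma \ref{agmon},
$$\int\frac{|Pg\cdot f_x|^2}{\hat b}\lesssim\int|Pg|^2w_x\leq\|w_x^tPg\|^2\leq4.$$
Lemma \ref{dimension} now gives $|Pg(x)|^2\,b(x)/\hat b(x)\lesssim B_{\hat b}(x)$. Taking the supremum over $g$, we obtain
$$\int M(x,y)\,w_x(y)^{-2t}dy\lesssim\frac{B_{\hat b}(x)}{b(x)}\cdot\frac{\hat b(x)}{b(x)}.$$
The two factors on the right have expectations $\lesssim V/p(\eps)$ and $\lesssim1$. Apply Jensen's inequality in $y$, and then the inequality $\E\log^+\xi\leq\log(1+\E\xi)$ to each factor. This gives
\begin{equation}\label{moment}
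2t\,\E\log\frac1{w_x(y)}\lesssim1+\log^+\frac V{p(\eps)}.
\end{equation}

Finally, \eqref{twostep} yields
$$\frac{M(y,z)}{M_2(x,z)}\leq\frac{B_b(y)}{\hat b(y)}\cdot\frac{w_x(y)\hat b(y)}{M(x,y)}\cdot\frac1{w_x(y)}.$$
The first factor has expectation $\lesssim V/p(\eps)$, since $b\lesssim\hat b$. The second has expectation $\lesssim1$ by \eqref{weight}. Together with \eqref{moment}, this proves \eqref{goal}.
\end{proof}

\noindent\emph{The proof of Theorem \ref{general}.} Take $\mu,\nu$ from Proposition \ref{entropy}. Apply Proposition \ref{linear} with the measure $\nu_x$, integrate over $x\in F$, and use Proposition \ref{index}. \qed

\medskip
\noindent\emph{The proof of Theorem \ref{main}.} Let $\Psi_\eps$ be the automorphism of $H^{\mathrm{even}}(X,\R)$ that multiplies $H^{2j}$ by $(1+2\eps)^j$. Applying it to $e^{K/2}\hat A(X)$ gives
$$(1+2\eps)^n\chi(X,K_X)=\int_X\frac{\Psi_\eps\hat A(X)}{\hat A(X)}\;e^{(\frac12+\eps)K}\hat A(X).$$
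The quotient equals $1$ plus a combination of Pontryagin monomials of positive degree, whose coefficients are universal polynomials in $\eps$ vanishing at $\eps=0$. By \eqref{pont}, these monomials are represented by Chern--Weil forms on $Y$ of degree at least $4$ and norm $\lesssim1$.

Given $q$, choose $\eps$ as in Lemma \ref{poly}, so that $p(\eps)\gtrsim q^{-n}V$. Theorem \ref{general} gives
$$\bigl|(1+2\eps)^n\chi(X,K_X)-p(\eps)\bigr|\lesssim q^{-1/2}(1+\log q)\,p(\eps).$$
Fix $q=q(n,a)$ so large that the left side is at most $p(\eps)/2$. Then $\chi(X,K_X)\gtrsim p(\eps)\gtrsim V$, which is the first assertion.

The second follows from the chain
$$V\lesssim\chi(X,K_X)\leq(-1)^n\chi(X)\lesssim\Vol(Y)\lesssim\|Y\|=\|X\|\lesssim V,$$
where $\|\cdot\|$ is the simplicial volume. The second inequality holds because $X$ is K\"ahler hyperbolic, so that $(-1)^{n-j}\chi(X,\Omega^j_X)\geq0$ for all $j$ \cite{Gro91,CY18}. The third follows from the Gauss--Bonnet formula on $Y$. The last two are the Thurston and Gromov inequalities, for $\sec\leq-1$ and for a lower Ricci bound respectively \cite[\S\S0.3, 0.5]{Gro82}. \qed

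\medskip
\noindent\emph{The proof of Theorem \ref{finite}.} Theorem \ref{main} bounds $V$. By \eqref{values}, only finitely many Hilbert polynomials occur. By Matsusaka's theorem \cite{Mat72}, a fixed power of $K_X$ is very ample for all these $X$. So they are parametrized by open subsets of finitely many Hilbert schemes, and these have finitely many components. The first assertion is a special case of the second, after rescaling the metric of $Y$. \qed

\medskip
The Chern classes themselves are therefore almost determined by the homotopy type.

\begin{corollary}
Let $Y$ be a closed manifold of negative sectional curvature and real dimension $2n\geq4$. As $h:Y\to X$ ranges over all homotopy equivalences to compact K\"ahler manifolds, only finitely many classes $h^*c_j(X)\in H^{2j}(Y,\mathbb Z)$ occur.
\end{corollary}

\begin{proof}
Chern classes are constant in a deformation family. For a fixed $X$ there are finitely many homotopy classes of equivalences $h$, because $\mathrm{Out}(\Gamma)$ is finite \cite[5.4.A]{Gro87}.
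\end{proof}

\section{Bounded cocycles in negative curvature}\label{cocycles}

It remains to prove Proposition \ref{linear}. We construct a cocycle that decays on long thin simplices and has bounded rank when its variables are separated into two groups. These two properties allow us to sum it scale by scale. The letter $\theta$ denotes positive constants depending only on $n$ and $a$.

\subsection{Construction of the cocycle}
Take a locally finite, $\Gamma$-invariant, $1$-dense subset of $\tilde Y$, and give its points independent uniform marks in $[0,1]$. Greedy selection in the order of the marks almost surely produces a $1$-separated, $2$-dense subset $\V$, whose law is $\Gamma$-invariant. (A random net avoids any dependence on the injectivity radius of $Y$.) Join points of $\V$ at distance at most $5$. The resulting graph has degree $O(1)$ and is quasi-isometric to $\tilde Y$ with constants $O(1)$.

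Let $d$ be the graph metric and $(x|y)_v=\frac12(d(v,x)+d(v,y)-d(x,y))$. There is an integer $1\leq\delta\lesssim1$ such that $(x|z)_v\geq\min\{(x|y)_v,(y|z)_v\}-\delta$, and such that geodesics $[v,x]$ and $[v,y]$ stay $\delta$-close up to time $(x|y)_v$.

The \emph{$R$-type} of $x$ at $v$ is the restriction of $d(x,\cdot)-d(x,v)$ to the ball $B(v,R+10\delta)$. There are $O_R(1)$ types. The types of $x$ and $y$ determine whether $(x|y)_v\leq R$, and in that case they determine its value. To see this, minimize $d(x,\cdot)+d(y,\cdot)$ over the ball.

The next lemma is a variant of Mineyev's construction \cite{Min01}. Its constants also depend on $N$, which will be fixed afterwards.

\begin{lemma}\label{chain}
For an integer $N\geq10\delta$ there are probability measures $\lambda_m(x)$ on $B(m,N)$, canonically defined for $m,x\in\V$, with the following properties.
\begin{enumerate}
\item If $d(m,x)>N$, then $\lambda_m(x)$ is carried by vertices at distance $N$ from $m$ and within $2\delta$ of $[m,x]$.
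\item $\|\lambda_m(x)-\lambda_m(y)\|_1\lesssim e^{-\theta(x|y)_m}$.
\item For fixed $v$ and $R$, the functions $x\mapsto\one_{\{(m|x)_v\leq R\}}\lambda_m(x)(z)$, with $m,z\in\V$, span a space of dimension $O_R(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a Markov chain as follows. From a vertex $x$ with $lN<d(m,x)\leq(l+1)N$, $l\geq1$, jump to a uniformly chosen vertex $z$ on the sphere $S(m,lN)$ such that $z$ is within $\delta$ of a point where some geodesic $[m,x]$ meets this sphere. Stop on reaching $B(m,N)$, and let $\lambda_m(x)$ be the law of the last vertex.

By induction, each state is within $2\delta$ of the point of $[m,x]$ on the same sphere. This gives (1). On a sphere of radius at most $(x|y)_m$, states of the chains from $x$ and $y$ are therefore within $5\delta$ of each other, so they have a common successor. Each vertex has $O(1)$ successors. The two chains can thus be coupled to merge with probability $\gtrsim1$ at each such step, which gives (2).

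For (3), suppose $(m|x)_v\leq R$, and interrupt the chain at its first state $z'$ with $d(m,z')\leq d(m,v)+N$. Then $d(v,z')=O_R(1)$, and
$$\lambda_m(x)=\sum_{z'}\mathrm{Prob}_{m,x}(z')\,\lambda_m(z').$$
The transitions up to this time involve $d(m,y)$ only at vertices with $(m|y)_v\leq R'$, where $R'=O_R(1)$. Hence the function $x\mapsto\one_{\{(m|x)_v\leq R\}}\mathrm{Prob}_{m,x}(z')$ depends only on $z'$, on the $R'$-type of $m$ at $v$, and on $d(m,v)$ modulo $N$.
\end{proof}

Choose a smooth partition of unity $(\chi_m)_{m\in\V}$ by normalizing radial bump functions supported in Riemannian balls of radius $3$. For $x\in\V$, pick independent vertices $z_m$ with laws $\lambda_m(x)$, and define a random vector field on $\tilde Y$ by
$$\xi_x(y)=\sum_m\chi_m(y)\exp_y^{-1}(z_m).$$
By Lemma \ref{chain}(1) and the Morse lemma, we can fix $N=N(n,a)$ so that, outside a ball of radius $O(1)$ around $x$, the vector $\xi_x(y)$ has length at least $10$ and makes an angle less than $1/10$ with $\exp_y^{-1}(x)$. Hessian comparison gives $|\xi_x|+|\nabla\xi_x|\lesssim1$.

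Let $\Phi$ be a Thom form of $T\tilde Y$, supported in the unit disc bundle and given by a universal expression in the Levi-Civita connection and its curvature \cite{MQ86}. For $x_0,\dots,x_j\in\V$ take independent fields $\xi_{x_i}$, and define a $j$-current by
$$Z(x_0,\dots,x_j)(\alpha)=\pm\,\E\int_{\Delta^j\times\tilde Y}\Bigl(\sum_it_i\xi_{x_i}\Bigr)^*\Phi\wedge\alpha .$$
Seen from a point far from all the geodesics $[x_i,x_{i'}]$, the points $x_i$ lie in nearly the same direction, so $|\sum t_i\xi_{x_i}|>1$ there. Thus $Z(x_0,\dots,x_j)$ is supported within distance $O(1)$ of these geodesics. It is alternating in the $x_i$. With suitable signs, depending on $j$, Stokes' formula shows that $Z$ is a chain map. Also $Z(x)(1)=1$, because this is the index of the field $\exp_y^{-1}(x)$ at its only zero.

Put $c^\V(x_0,\dots,x_k)=Z(x_0,\dots,x_k)(\eta)$, with $\eta$ lifted to $\tilde Y$.

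\begin{lemma}\label{structure}
\begin{enumerate}
\item Let $s$ be the difference between the largest and the smallest of the numbers $(x_i|x_j)_{x_0}$, $1\leq i<j\leq k$. Then $|c^\V(x_0,\dots,x_k)|\lesssim e^{-\theta s}$.
\item Fix $v$, $R$ and $I\subset\{1,\dots,k\}$, and let $I^c$ be the complement of $I$ in $\{0,\dots,k\}$. Multiply $c^\V$ by the indicator of the condition
$$(x_i|x_j)_v\leq R\qquad(i\in I,\ j\in I^c).$$
As a matrix indexed by $x_I$ and $x_{I^c}$, the product has rank $O_R(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $c^\V=\sum_m\phi_m$ with $\phi_m=Z(x_0,\dots,x_k)(\chi_m\eta)$. Let $\Lambda_m(x)$ be the product of the $O(1)$ measures $\lambda_{m'}(x)$ for which $\chi_m\chi_{m'}\neq0$. Then $\phi_m$ is an alternating multilinear function of $\Lambda_m(x_0),\dots,\Lambda_m(x_k)$ with coefficients $O(1)$. By Lemma \ref{chain}(2),
$$|\phi_m|\lesssim e^{-\theta\sigma(m)},\qquad\sigma(m)=\max_{0\leq i<j\leq k}(x_i|x_j)_m.$$
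We use the identity
\begin{equation}\label{base}
(x_i|x_j)_{x_0}=d(x_0,m)+(x_i|x_j)_m-(x_0|x_i)_m-(x_0|x_j)_m.
\end{equation}
It shows that $s\leq3\sigma(m)$ and $|d(x_0,m)-(x_1|x_2)_{x_0}|\leq2\sigma(m)$. The vertices $m$ with $\phi_m\neq0$ lie within $O(1)$ of the geodesics $[x_0,x_i]$, so $O(1+\sigma)$ of them have $\sigma(m)\leq\sigma$. Summation gives (1).

For (2), note that $\phi_m\neq0$ forces $m$ to be within $O(1)$ of some $[v,x_i]$. So for a suitable $R'=R+O(1)$, either $(m|x_j)_v\leq R'$ for all $j\in I^c$, or $(m|x_i)_v\leq R'$ for all $i\in I$. Fix the $R'$-types of all the variables. Each alternative is then a condition on $m$ alone. Under the first, Lemma \ref{chain}(3) places $\phi_m$, as a function of $x_{I^c}$, in a space of dimension $O_R(1)$ that does not depend on $m$. So the sum of these $\phi_m$ has rank $O_R(1)$. The remaining $\phi_m$ are treated in the same way, as functions of $x_I$.
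\end{proof}

Extend $Z$ and $c^\V$ to points of $\tilde Y$ by sending each point to the nearest vertex, with ties broken by the marks. Let $c$ be the expectation of $c^\V$ over the marks. It is a bounded cocycle. The expectation of $Z$ is an equivariant, augmentation-preserving chain map from the bar complex of an orbit to the compactly supported currents on $\tilde Y$. These currents form a resolution of $\R$, so this map is equivariantly homotopic to the one given by geodesic simplices. Hence $[c]=[\eta]$.

\subsection{Factorization}
Fix the net $\V$ and a vertex $o$, and write $(x|y)=(x|y)_o$. Choose a spanning tree consisting of geodesics from $o$. For $t\leq d(o,x)$, let $x^t$ be the ancestor of $x$ at distance $\lfloor t\rfloor$ from $o$.

For a function $G$ on $\V^j$, let $\|G\|_\pi$ be the least number such that, on every finite product set, $G$ is a linear combination of products $g_1(x_1)\cdots g_j(x_j)$ with $|g_i|\leq1$ and with coefficients of total absolute value at most $\|G\|_\pi$.

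We need the following form of Auerbach's lemma. A finite-dimensional space $U$ of bounded functions has a basis $(g_\alpha)$ and points $(\zeta_\alpha)$ such that
\begin{equation}\label{auerbach}
|g_\alpha|\leq2,\qquad g=\sum_\alpha g(\zeta_\alpha)g_\alpha\quad(g\in U).
\end{equation}
Indeed, choose the points so that the evaluation determinant of some basis is at least half its supremum in modulus, and use Cramer's rule.

For an array $r=(r_{ij})_{1\leq i<j\leq k}$ of half-integers, let $c_r(x_1,\dots,x_k)$ equal $c^\V(o,x_1,\dots,x_k)$ if $(x_i|x_j)=r_{ij}$ for all $i<j$, and zero otherwise.

\begin{lemma}\label{factor}
$\|c_r\|_\pi\lesssim e^{-\theta(\max r-\min r)}$.
\end{lemma}

\begin{proof}
Assume $c_r\neq0$. Starting from the singletons of $\{1,\dots,k\}$, repeatedly merge two clusters joined by a largest remaining $r_{ij}$. Let $t_I$ be the value at which a proper cluster $I$ is merged with another. Then $r_{ij}\leq t_I$ if exactly one of $i,j$ is in $I$, and $r_{ij}\geq t_I-k\delta$ if both are.

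Put $v_I(x)=x_{\min I}^{t_I}$. On the support of $c_r$, hyperbolicity and \eqref{base} show that the vertex $v=v_I(x)$ satisfies the condition of Lemma \ref{structure}(2) with $R=O(1)$. Let $U_{I,v}$ be the span of the functions
$$x_I\mapsto\one_{\{v_I(x)=v\}}\,c_r(x)$$
as the other variables vary. By \eqref{base}, the constraints $(x_i|x_j)=r_{ij}$ with $i\in I$ and $j\notin I$ involve $x_i$ only through its type at $v$. So $\dim U_{I,v}=O(1)$, by Lemma \ref{structure}(2).

We claim that $\|G\|_\pi\lesssim\sup|G|$ whenever $G=\sum_vG_v$ with $G_v\in U_{I,v}$, and also when $I=\{1,\dots,k\}$ and $G=c_r$. For singletons this is clear. Suppose that $I$ is obtained by merging $I'$ and $I''$. If $I$ is proper, then $v_I(x)$ is determined by $v_{I'}(x)$ or by $v_{I''}(x)$. So in all cases, once these two vertices are fixed to be $v'$ and $v''$, the function $G$ lies in $U_{I',v'}\otimes U_{I'',v''}$. By \eqref{auerbach},
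$$G=\sum_{\alpha,\beta}\ \sum_{v',v''}G(\zeta_{v',\alpha},\zeta_{v'',\beta})\;g_{v',\alpha}\otimes g_{v'',\beta}.$$
Only pairs with $d(v',v'')=O(1)$ occur, and they split into $O(1)$ matchings. Fix $\alpha$, $\beta$ and one matching. The inner sum then has the form $\sum_eG'_e\otimes G''_e$, where the $G'_e$ have disjoint supports and so do the $G''_e$. With independent random signs $\epsilon_e$ it equals
$$\E\Bigl[\Bigl(\sum_e\epsilon_eG'_e\Bigr)\otimes\Bigl(\sum_e\epsilon_eG''_e\Bigr)\Bigr].$$
The claim follows by induction, and Lemma \ref{structure}(1) finishes the proof.
\end{proof}

\subsection{The proof of Proposition \ref{linear}}
Push $\mu_y$ and $\nu$ forward to $\V$. Let $u=P(\cdot,x)$, and put
$$\mathcal E=\int_{\tilde X}|u(y)|^2\bigl(1+H(\mu_y|\nu)\bigr)dy.$$
We may assume that $\mathcal E<\infty$. For a bounded function $g$ on $\V$, let $g^\mu$ denote multiplication by $y\mapsto\int g\,d\mu_y$. By \eqref{absolute}, there is a finite complex measure $\Theta$ on $\V^k$ with
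$$\Theta(g_1\otimes\dots\otimes g_k)=\langle g_1^\mu Pg_2^\mu\cdots Pg_k^\mu u,u\rangle.$$
It suffices to prove that
\begin{equation}\label{rooted}
\bigl|\Theta\bigl(c^\V(o,\cdot)\bigr)\bigr|\lesssim\mathcal E,
\end{equation}
since we can then average over $o$ with respect to $\mu_x$, and over the marks. As $\Theta$ is finite, we may cut all functions off to a finite product set. No estimate below depends on this cutoff.

\medskip
\noindent\emph{Step 1. Sparse families.} For $A\subset\V$ put $e(A)=\|\one_A^\mu u\|^2$. If $G$ vanishes unless $x_1\in A$ and $x_k\in B$, then
\begin{equation}\label{ends}
|\Theta(G)|\leq\|G\|_\pi\sqrt{e(A)e(B)}.
\end{equation}
Sets with $\nu(A)=0$ have $e(A)=0$. Call a family of sets \emph{sparse} if it is divided into levels $l\geq0$ so that sets of level $l$ have $\nu$-mass $\lesssim2^{-l}$ and each vertex lies in $O(1)$ sets of each level. For a sparse family,
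\begin{equation}\label{sparse}
\sum_Ae(A)\lesssim\mathcal E.
\end{equation}
Indeed, let $f=d\mu_y/d\nu$. The sum of $\mu_y(A)^2$ over level $l$ is
$$\lesssim\sup_A\mu_y(A)\lesssim2^{-l/2}+\mu_y\{f>2^{l/2}\}.$$
The sum over $l$ is therefore $\lesssim1+\int\log^+f\,d\mu_y\lesssim1+H(\mu_y|\nu)$.

\medskip
\noindent\emph{Step 2. Reduction to a tree.} Set $\rho(x,y)=e^{-(x|y)}$ for distinct vertices and $\rho(x,x)=0$. This is a quasi-metric on $\V$, and it is geometrically doubling because the graph has bounded degree. The theorem of Hyt\"onen and Kairema \cite[\S4]{HK12} provides $O(1)$ systems of nested partitions of $\V$ into \emph{cubes}, indexed by generations $g\in\mathbb Z$, and a constant $L=L(n,a)>0$, with two properties. Cubes of generation $g$ have diameter $\lesssim e^{-Lg}$. Every set of diameter $\lesssim e^{-t}$ lies in a cube of one of the systems, of a generation $g$ with $|Lg-t|\lesssim1$. We regard the system and the generation as part of the data of a cube.

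For each $v$, choose such a cube $Q(v)$ containing $\{x:(x|v)\geq d(o,v)-\delta\}$, with $t=d(o,v)$. Consider distinct vertices $x_1,\dots,x_k$ whose smallest and largest products $(x_i|x_j)$, $i<j$, are $t$ and $t+s$. Assign this tuple to the cube $Q(x_2^t)$, which contains all the $x_i$.

Fix $s$ and a system. Let $G_Q$ be the restriction of $c^\V(o,\cdot)$ to the tuples with this value of $s$ that are assigned to $Q$. Polynomially many arrays $r$, in terms of $s$, contribute to $G_Q$. So by Lemma \ref{factor},
$$\vartheta:=\sup_Q\|G_Q\|_\pi\lesssim e^{-\theta s}.$$
Choose an integer $S\lesssim1+s$ so large that, for any tuple assigned to a cube $Q$, two distinct vertices in a common cube $S$ generations below $Q$ have product greater than $t+s+\delta$. Fix also the generation modulo $S$, and call the cubes $S$ generations below $Q$ its \emph{children}. The generations in use are bounded below, so we obtain a rooted forest. On the support of $G_Q$, the $x_i$ lie in pairwise different children of $Q$. We shall prove
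\begin{equation}\label{tree}
\Bigl|\sum_Q\Theta(G_Q)\Bigr|\lesssim\vartheta\,\mathcal E.
\end{equation}
Summing over the residues, the systems and $s$ then gives \eqref{rooted}.

Let $Q^+$ be a child of $Q$ of largest $\nu$-mass, and put $L_Q=Q\setminus Q^+$. Every other child has mass at most $\nu(Q)/2$. At most one $x_i$ lies in $Q^+$. We split $G_Q$ into three parts, according to whether $x_1,x_k\in L_Q$, or $x_1\in Q^+$, or $x_k\in Q^+$.

Give $L_Q$ the level $l$ with $2^{-l-1}<\nu(L_Q)\leq2^{-l}$. If three nested cubes $Q_1,Q_2,Q_3$ of increasing generation have sets $L_{Q_i}$ with a common point, then
$$\nu(L_{Q_3})\leq\nu(Q_3)\leq\nu(Q_2)/2\leq\nu(L_{Q_1})/2.$$
So the sets $L_Q$ of positive mass form a sparse family. By \eqref{ends} and \eqref{sparse}, the first part contributes $\lesssim\vartheta\mathcal E$. The other two parts are symmetric, and we treat the one with $x_1\in Q^+$.

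\medskip
\noindent\emph{Step 3. Blocks along a path.} The forest is partitioned into maximal paths $Q_0,Q_0^+,Q_0^{++},\dots$. Along one path, the sets $L_Q$ and the intersection $L_\infty$ of all its cubes partition $Q_0$. The set $L_\infty$ has at most one point. Attach the interval $[\nu(Q^+),\nu(Q)]$ to $L_Q$, and $[0,\nu(L_\infty)]$ to $L_\infty$. We discard the sets of mass zero, which contribute nothing by \eqref{ends}. Then $Q^+$ is the union of the sets whose midpoint is to the left of the midpoint of $L_Q$.

Use the Whitney decomposition of $\{0\leq t'<t<1\}$ into products $J'\times J$ of dyadic intervals of a common length $2^{-l}$, at distance $2^{-l}$ or $2^{1-l}$ from each other. Each interval occurs in $O(1)$ products. Let $A$ and $B$ be the unions of our sets with midpoints in $J'$ and in $J$. If both are nonempty, call $(A,B)$ a \emph{block} of level $l$. The part of $\sum_Q G_Q$ under consideration is the sum, over all paths and blocks, of the functions
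$$G_{A,B}=\one_A(x_1)\sum_{Q}G_Q,$$
where $Q$ runs over the cubes of the path whose set $L_Q$ has its midpoint in $J$.

The sets $A,B$ of all blocks form a sparse family. Indeed, midpoints in $J'$ and $J$ are within $4\cdot2^{-l}$ of each other. So each constituent of $A$ or $B$ has mass at most $8\cdot2^{-l}$, and $\nu(A),\nu(B)\lesssim2^{-l}$. Moreover $\nu(Q_0)\geq2^{-l}$. If a vertex lies in such a constituent, then every deeper path whose first cube contains this vertex starts inside that constituent. The masses of these first cubes at least halve from one path to the next, so only $O(1)$ of these paths have a block of level $l$.

\medskip
\noindent\emph{Step 4. The estimate for one block.} As $Q$ and $x_2,\dots,x_k$ vary within a block, the functions $x_1\mapsto G_Q(x_1,\dots,x_k)$ on $A$ span a space of dimension $O(1)$. This is clear if $A$ is a single vertex. Otherwise, let $t_A$ be the smallest product of two distinct vertices of $A$, and let $v=y^{t_A}$ for some $y\in A$.

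Suppose that $G_Q(x_1,\dots,x_k)\neq0$ with $x_1\in A$. Since $A\subset Q^+$, we have $t_A>t+s+\delta$. Hence $(y|x_j)\leq t+s+\delta<t_A$ for all $y\in A$ and $j\geq2$. It follows that $(y|o)_v$ and $(y|x_j)_v$ are $O(1)$ for all $y\in A$. Lemma \ref{structure}(2) now applies with $I=\{1\}$ at the fixed vertex $v$. The conditions defining $G_Q$ involve $x_1$ only through the products $(x_1|x_j)$, and so, by \eqref{base}, only through its type at $v$. This proves the bound on the dimension.

By \eqref{auerbach}, we can therefore write
$$G_{A,B}=\sum_\alpha g_\alpha(x_1)\sum_QG_Q(\zeta_\alpha,x_2,\dots,x_k),$$
with $O(1)$ points $\zeta_\alpha\in A$ and functions $|g_\alpha|\leq2\cdot\one_A$. The function $G_Q(\zeta_\alpha,\cdot)$ is supported in $L_Q^{k-1}$ and has $\pi$-norm at most $\vartheta$. Put $w=P\,\overline{g_\alpha}^{\,\mu}u$, so that $\|w\|\leq2\sqrt{e(A)}$. Since $k\geq3$, the variables $x_2$ and $x_k$ are different, and so
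$$\bigl|\Theta\bigl(g_\alpha\otimes G_Q(\zeta_\alpha,\cdot)\bigr)\bigr|\leq\vartheta\,\|\one_{L_Q}^\mu w\|\,\|\one_{L_Q}^\mu u\|.$$
The sets $L_Q$ in the block are disjoint with union $B$, so $\sum_Q\mu_y(L_Q)^2\leq\mu_y(B)^2\leq1$. The Cauchy--Schwarz inequality gives
$$|\Theta(G_{A,B})|\lesssim\vartheta\sqrt{e(A)e(B)}\leq\vartheta\bigl(e(A)+e(B)\bigr).$$
Summing over the blocks with \eqref{sparse} proves \eqref{tree}, and with it Proposition \ref{linear}. \qed

\begin{thebibliography}{LSWZ26}

\bibitem[Ati76]{Ati76} M. F. Atiyah, Elliptic operators, discrete groups and von Neumann algebras, Ast\'erisque 32--33 (1976), 43--72.

\bibitem[Can84]{Can84} J. W. Cannon, The combinatorial structure of cocompact discrete hyperbolic groups, Geom. Dedicata 16 (1984), 123--148.

\bibitem[CY18]{CY18} B.-L. Chen and X. Yang, Compact K\"ahler manifolds homotopic to negatively curved Riemannian manifolds, Math. Ann. 370 (2018), 1477--1489.

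\bibitem[CM90]{CM90} A. Connes and H. Moscovici, Cyclic cohomology, the Novikov conjecture and hyperbolic groups, Topology 29 (1990), 345--388.

\bibitem[Fuj75]{Fuj75} T. Fujita, On the structure of polarized varieties with $\Delta$-genera zero, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 22 (1975), 103--115.

\bibitem[Gro82]{Gro82} M. Gromov, Volume and bounded cohomology, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem[Gro87]{Gro87} M. Gromov, Hyperbolic groups, in: Essays in group theory, Springer, 1987, 75--263.

\bibitem[Gro91]{Gro91} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Differential Geom. 33 (1991), 263--292.

\bibitem[Har88]{Har88} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, C. R. Acad. Sci. Paris S\'er. I 307 (1988), 771--774.

\bibitem[HK12]{HK12} T. Hyt\"onen and A. Kairema, Systems of dyadic cubes in a doubling metric space, Colloq. Math. 126 (2012), 1--33.

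\bibitem[Jol90]{Jol90} P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem[Kol91]{Kol91} J. Koll\'ar, Flips, flops, minimal models, etc., Surveys in Differential Geometry 1 (1991), 113--199.

\bibitem[Kot08]{Kot08} D. Kotschick, Chern numbers and diffeomorphism types of projective varieties, J. Topol. 1 (2008), 518--526.

\bibitem[KP70]{KP70} S. Kwapie\'n and A. Pe{\l}czy\'nski, The main triangle projection in matrix spaces and its applications, Studia Math. 34 (1970), 43--68.

\bibitem[LS84]{LS84} Peter Li and R. Schoen, $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds, Acta Math. 153 (1984), 279--301.

\bibitem[Li19]{Li19} Ping Li, K\"ahler hyperbolic manifolds and Chern number inequalities, Trans. Amer. Math. Soc. 372 (2019), 6853--6868.

\bibitem[LSWZ26]{LSWZ26} Y. Li, H. Sun, Z. Wang and X. Zhou, Disc functionals and rational curves, arXiv:2611.30833.

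\bibitem[MM01]{MM01} M. Marcolli and V. Mathai, Twisted index theory on good orbifolds, II: fractional quantum numbers, Comm. Math. Phys. 217 (2001), 55--87.

\bibitem[MQ86]{MQ86} V. Mathai and D. Quillen, Superconnections, Thom classes, and equivariant differential forms, Topology 25 (1986), 85--110.

\bibitem[Mat72]{Mat72} T. Matsusaka, Polarized varieties with a given Hilbert polynomial, Amer. J. Math. 94 (1972), 1027--1077.

\bibitem[Min01]{Min01} I. Mineyev, Straightening and bounded cohomology of hyperbolic groups, Geom. Funct. Anal. 11 (2001), 807--839.

\bibitem[Mis74]{Mis74} A. S. Mishchenko, Infinite-dimensional representations of discrete groups, and higher signatures, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974), 81--106.

\bibitem[OAI26]{OAI26} OpenAI, Canonical ampleness of compact hyperbolic K\"ahler manifolds, preprint, 2026, github.com/openai/math.

\bibitem[PPT15]{PPT15} M. J. Pflaum, H. Posthuma and X. Tang, The transverse index theorem for proper cocompact actions of Lie groupoids, J. Differential Geom. 99 (2015), 443--472.

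\bibitem[QT26]{QT26} X. Qin and Y. Tian, Hyperbolicity, canonical ampleness, and compact complex spaces of general type, arXiv:2611.41453.

\bibitem[ST16]{ST16} S. Schreieder and L. Tasin, Algebraic structures with unbounded Chern numbers, J. Topol. 9 (2016), 849--860.

\bibitem[Siu80]{Siu80} Y.-T. Siu, The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds, Ann. of Math. 112 (1980), 73--111.

\bibitem[ST83]{ST83} D. D. Sleator and R. E. Tarjan, A data structure for dynamic trees, J. Comput. System Sci. 26 (1983), 362--391.

\bibitem[Yau77]{Yau77} S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.

\bibitem[Zhe95]{Zhe95} F. Zheng, First Pontrjagin form, rigidity and strong rigidity of nonpositively curved K\"ahler surface of general type, Math. Z. 220 (1995), 159--169.

\end{thebibliography}
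\end{document}
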